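\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\lk}{lk}

\begin{document}

\title{Comparing Legendrian and transverse knots is PSPACE-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is PSPACE-hard to decide whether two Legendrian knots in the standard contact $3$--sphere are Legendrian isotopic, even when they are known to have the same smooth type and the same classical invariants. The same holds for transverse knots. We also show that deciding whether a Legendrian knot is a double positive stabilization is PSPACE-complete. For the proofs we associate Legendrian knots to the independent sets of a graph and determine exactly how far their positive stabilizations can be positively destabilized.
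\end{abstract}

\maketitle

\section{Introduction}

Legendrian and transverse knots have been classified in a number of knot types, among them the unknot \cite{EF}, torus knots \cite{EH01} and twist knots \cite{ENV}. The study of cables has shown how intricate the answer can be \cite{CEM, EH05, ELT}. For arbitrary knot types, Dynnikov and Prasolov \cite{DP23} gave an algorithm that decides whether two Legendrian, or two transverse, knots are isotopic, and noted that in general its complexity is too high for practical use. This leaves open whether there is an efficient method, at least once the smooth knot type is understood. For smooth knots, Lackenby \cite{Lac26} has shown that recognizing any fixed knot type is in NP. Various problems about links and diagrams are NP-hard \cite{MRST, MSS, KT, Lac17}, but we know of no earlier hardness result for the isotopy problem itself, whether for smooth, Legendrian or transverse knots.

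We show here that the Legendrian and transverse problems are PSPACE-hard, and that they remain so when the smooth problem is taken away. The proof is built on two ideas from the work of Chakraborty, Etnyre and Min on cables \cite{CEM}. The first is that a cable can be ``Legendrian large'' if there are stabilizations elsewhere to pay for it. The second is that any Legendrian representative of a suitable satellite has a simpler ``underlying'' object, which can be followed through a smooth isotopy in finitely many steps.

\smallskip
\noindent
{\bf Conventions.} All links are oriented and lie in $(\R^3,\ker(dz-y\,dx))\subset(S^3,\xi_{std})$. As input to an algorithm, a Legendrian knot is given by a front and a transverse knot by a braid word. Hardness always refers to polynomial time many-one reductions. We write $S_\pm$ for positive and negative stabilization.

\subsection{The isotopy problem}\label{introiso}

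Our main result is the following.

\begin{theorem}\label{main}
The following problems are PSPACE-hard.
\begin{enumerate}
\item Decide whether two given Legendrian knots are Legendrian isotopic.
\item Decide whether two given transverse knots are transversely isotopic.
\end{enumerate}
Both remain PSPACE-hard when restricted to pairs of knots that are smoothly isotopic and have the same classical invariants.
\end{theorem}

So unless $\mathrm{P}=\mathrm{PSPACE}$, no invariant that can be computed and compared in polynomial time classifies the Legendrian, or the transverse, representatives of every knot type. The theorem also limits how short isotopies can be. The moves in the next statement are recalled in Section~\ref{fronts}.

\begin{corollary}\label{moves}
Unless $\mathrm{NP}=\mathrm{PSPACE}$, the number of moves needed to pass between two fronts of the same Legendrian knot is not bounded by any one polynomial in the sizes of the fronts. The same is true for braid words representing the same transverse knot.
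\end{corollary}

For a closely related problem we can determine the complexity exactly.

\begin{theorem}\label{complete}
Deciding whether a given Legendrian knot is isotopic to $S_+^2(L')$ for some Legendrian knot $L'$ is PSPACE-complete.
\end{theorem}

\subsection{Knots associated to graphs}

The results above come from a statement about the mountain ranges of certain satellite knots. A set of vertices of a graph is \emph{independent} if no two of them are adjacent. Given an integer $k\geq 0$, we call two independent sets \emph{$k$-equivalent} if they are joined by a sequence of independent sets, all of size at least $k$, in which each step adds or removes one vertex.

\begin{theorem}\label{graph}
Let $G$ be a finite simple graph with at least one edge. There is a knot type $K_G$, and for each independent set $I$ a Legendrian representative $L_I$ whose front can be computed from $(G,I)$ in polynomial time, with the following properties. For $0\leq k\leq |I|$ set $L_{I,k}=S_+^{|I|-k}(L_I)$.
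\begin{enumerate}
\item\label{g1} If $v\notin I$ and $I\cup\{v\}$ is independent, then $L_I$ is Legendrian isotopic to $S_+(L_{I\cup\{v\}})$. Hence $L_{I,k}$ and $L_{J,k}$ are Legendrian isotopic whenever $I$ and $J$ are $k$-equivalent.
\item\label{g2} For each $h\geq 0$ the following are equivalent:
\begin{enumerate}
\item $I$ is $k$-equivalent to an independent set of size at least $k+h$,
\item $L_{I,k}$ is an $h$-fold positive stabilization of a Legendrian knot,
\item the positive transverse push-off of $L_{I,k}$ is an $h$-fold stabilization of a transverse knot.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{example}
Let $G$ be the complete bipartite graph with parts $I$ and $J$, where $0<|I|<|J|$. For $k\geq 1$, only subsets of $I$ are $k$-equivalent to $I$. So the push-off of $L_I$ does not destabilize, although its self-linking number is $2(|J|-|I|)$ less than that of the push-off of $L_J$. It takes exactly $|I|$ stabilizations to make it a stabilization of the latter. Behavior of this kind was found for cables of torus knots in \cite{ELT}.
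\end{example}

\begin{remark}
The knot $K_G$ is a band sum of unknots, one of which is assigned to each vertex of $G$. The unknot of a vertex can shed a zigzag provided every strand passing through it gives one up. The strands have only enough zigzags for this to happen on an independent set of vertices, which leads to Item~\eqref{g1}. For Item~\eqref{g2} we tie a left handed trefoil in each band. This lets us cut the bands of \emph{any} Legendrian representative of $K_G$ and read off an underlying independent set. Unlike the underlying knot of a positive cable in \cite[Section~3]{CEM}, this set depends on choices, but it can only change by one vertex at a time.
\end{remark}

We give no upper bound for the problems in Theorem~\ref{main}, and our hard instances are stabilized satellite knots. This suggests two questions.

\begin{question}
Is the Legendrian isotopy problem in PSPACE?
\end{question}

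\begin{question}
Does it remain PSPACE-hard for hyperbolic knots, or for knots with maximal Thurston-Bennequin invariant?
\end{question}

\medskip
\noindent
{\bf Organization:} Section~\ref{background} collects the results we quote, together with two preliminary lemmas, one on convex disks and one on independent sets. In Section~\ref{construction} we build the knots $L_I$ and prove Item~\eqref{g1} of Theorem~\ref{graph}. Underlying sets are defined in Section~\ref{underlying}, where we prove Item~\eqref{g2}. Section~\ref{complexity} derives the results of Section~\ref{introiso}.

\section{Background}\label{background}

We take for granted the basic theory of Legendrian knots \cite{Etn} and of convex surfaces \cite{Gir, Hon}. Subsections~\ref{invariants} and~\ref{fronts} fix notation for invariants and diagrams. Subsection~\ref{convex} contains the convex surface theory we need, and Subsection~\ref{sets} the combinatorial problem from which we reduce.

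\subsection{Classical invariants}\label{invariants}

For a Legendrian link $\Lambda$ we write $\slk(\Lambda)=\tb(\Lambda)-\rot(\Lambda)$, which is the self-linking number of its positive transverse push-off. In a front, $\tb$ is the writhe minus half the number of cusps, and $2\rot$ is the number of down cusps minus the number of up cusps. A crossing is positive exactly when its two strands run in the same horizontal direction. If $\Lambda$ has components $\Lambda^i$, then
\begin{equation}\label{total}
\slk(\Lambda)=\sum_i\slk(\Lambda^i)+2\sum_{i<j}\lk(\Lambda^i,\Lambda^j).
\end{equation}
Bennequin's inequality \cite{Ben} says that $\slk(\Lambda)\leq-\chi(\Sigma)$ for every Seifert surface $\Sigma$ of $\Lambda$. In particular, for a Legendrian unknot $c$ the number
\[
\delta(c)=\tfrac12(-1-\slk(c))
\]
is a non-negative integer.

The stabilization $S_+$ adds a \emph{positive zigzag}, that is, two down cusps. It lowers $\slk$ by $2$ and stabilizes the push-off. The stabilization $S_-$ does not change the push-off. Every transverse knot is the push-off of a Legendrian knot, and two Legendrian knots have transversely isotopic push-offs if and only if they have a common negative stabilization \cite{EFM, EH01}.

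We will use that \emph{changes in $\slk$ caused by modifying a Legendrian link inside disjoint balls are additive}. For $\rot$ this holds because it is the total turning of the tangent vector in a trivialization of $\xi_{std}$. For $\tb$, the linking number of the link with a small Reeb push-off, it holds because each modification adds a $1$--cycle contained in its ball, and cycles in disjoint balls have linking number zero.

\subsection{Fronts, rectangular diagrams and braids}\label{fronts}

We record a generic front as a word read from left to right, numbering the strands from the top. The letter $l_i$ is a left cusp whose branches become strands $i$ and $i+1$, the letter $r_i$ is a right cusp joining strands $i$ and $i+1$, and $\sigma_i$ is a crossing of these strands. A \emph{move} on fronts is a Legendrian Reidemeister move or an interchange of consecutive letters involving disjoint strands, with the necessary renumbering. Two instances of the second Reidemeister move are
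\begin{equation}\label{R2}
l_2\sim l_1\sigma_2\sigma_1\qquad\text{and}\qquad \sigma_1\sigma_2r_1\sim r_2.
\end{equation}
A \emph{move} on braid words is a braid relation, the insertion or deletion of a canceling pair of letters, a cyclic permutation, or a positive Markov stabilization or its inverse. These generate transverse isotopy \cite{OS, Wri}.

A rectangular (or grid) diagram $R$ determines a Legendrian knot $L_R$. A front can be converted in polynomial time into a rectangular diagram of the same Legendrian knot, and this into a braid word for its positive push-off; see \cite{KN} for the procedures. Exchange moves on $R$ preserve its size and the Legendrian type of $L_R$. One of the four oriented types of stabilization of $R$ induces $S_+$, and we call it \emph{positive}. We need the next result only for the upper bound in Theorem~\ref{complete}.

\begin{theorem}[Dynnikov and Prasolov \cite{DP13}, see also {\cite[Theorem~1.2]{DP23}}]\label{monotone}
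If $L_R$ is Legendrian isotopic to $S_+(L')$, then exchange moves and a single positive destabilization take $R$ to a rectangular diagram of $L'$.
\end{theorem}

\subsection{Solid tori and convex disks}\label{convex}

Negative torus knots are uniformly thick. We use the following case of this fact.

\begin{theorem}[Etnyre and Honda {\cite[Theorem~1.2]{EH05}}]\label{thick}
Any solid torus in $(S^3,\xi_{std})$ whose core is a left handed trefoil can be thickened, by adding a collar, to a standard neighborhood of a Legendrian left handed trefoil.
\end{theorem}

The boundary of a standard neighborhood has two dividing curves of integer slope. After a small isotopy it therefore contains a Legendrian meridian with $\tb=-1$. A disk bounded by such an unknot can be made convex by a perturbation that fixes the boundary, is $C^0$-small near the boundary and is $C^\infty$-small elsewhere \cite[Section~3]{Hon}. Its dividing set meets the boundary twice and, by tightness, has no closed components. So it is a single arc. The next lemma lets us draw fronts near such a disk with no bound on their slopes.

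\begin{lemma}\label{chart}
Let $D$ be a convex disk with Legendrian boundary whose dividing set $\Gamma$ is one arc. Let $D\times[-\epsilon,\epsilon]$ be an invariant neighborhood, with second coordinate $x$. Then there is an open dense subset $O\subset D$, and a diffeomorphism $(y,z)\colon O\to\R\times(0,1)$, such that the contact structure on $O\times[-\epsilon,\epsilon]$ is $\ker(dz-y\,dx)$.
\end{lemma}

\begin{proof}
Write the contact form as $\beta+u\,dx$, where $\beta$ is a $1$--form and $u$ a function on $D$. Then $\Gamma=\{u=0\}$, and $\Omega=u\,d\beta+\beta\wedge du$ is an area form. Near $\Gamma$ the foliation $\ker\beta$ is nonsingular, transverse to $\Gamma$ and tangent to $\partial D$. So there $\beta=f\,dz$, where $f>0$ and $z$ maps $\Gamma$ diffeomorphically onto $[0,1]$. With $y=-u/f$ we get a parametrization $\theta(y,z)$ of a neighborhood of $\Gamma$, defined for small $|y|$, in which the contact form is $f(dz-y\,dx)$.

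On $D\setminus\Gamma$ put $\lambda=\beta/u$. Then $d\lambda=\Omega/u^2$ is an area form, and we define a vector field $X$ by $\iota_Xd\lambda=-\lambda$. Near $\Gamma$ we have $\lambda=-dz/y$ and $X=y\,\partial_y$, so $X$ extends smoothly to $D$. It is tangent to $\partial D$ because $\beta$ vanishes on $T\partial D$. Its flow $\varphi_t$ thus exists for all time, and $\varphi_t^*\lambda=e^{-t}\lambda$.

The rule $\theta(e^ty,z)=\varphi_t(\theta(y,z))$ extends $\theta$ to a local diffeomorphism $\R\times[0,1]\to D$. It is injective, since any two points of the domain flow backwards into the original chart. It satisfies $\theta^*\lambda=-dz/y$ for all $y\neq0$, so the contact structure $\ker(dx+\lambda)$ has the required form.

The complement of the image of $\theta$ is a compact flow invariant subset of $D\setminus\Gamma$. Its $d\lambda$-area is finite and is rescaled by the flow, so it is zero. Hence $O=\theta(\R\times(0,1))$ is dense.
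\end{proof}

\subsection{Independent sets}\label{sets}

\begin{theorem}[Gopalan, Kolaitis, Maneva and Papadimitriou \cite{GKMP}]\label{sat}
Given a formula in conjunctive normal form with at most three literals per clause, and two satisfying assignments, it is PSPACE-complete to decide whether they are joined by a sequence of satisfying assignments in which each step changes one variable.
\end{theorem}

We translate this to graphs in the usual way, as in \cite{Ito}, and then add one vertex.

\begin{lemma}\label{reduction}
From an instance of the problem in Theorem~\ref{sat} one can compute in polynomial time a graph $G$ with at least one edge, an integer $k\geq0$, and independent sets $I$ and $J$ of sizes $k+1$ and $k+2$, such that
\begin{enumerate}
\item $J$ is the only independent set of size at least $k+2$, and
\item $I$ and $J$ are $k$-equivalent if and only if the two assignments are joined.
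\end{enumerate}
\end{lemma}

\begin{proof}
Discard all clauses that contain both a variable and its negation. Form a graph $G_0$ as follows. For each variable take an edge whose ends are its two literals. For each clause take a complete graph with a new vertex for each literal of the clause, and join this vertex to the opposite literal on the edge of its variable. The vertices of $G_0$ are partitioned into cliques, one for each variable and one for each clause. Let $k+1$ be the number of these cliques.

An independent set of $G_0$ has at most $k+1$ elements. One with $k+1$ elements amounts to a satisfying assignment together with a choice of true literal in each clause. Let $I$ and $I'$ be such sets for the two given assignments.

In a $k$-equivalence from $I$ to $I'$ in $G_0$, successive sets of size $k+1$ differ in at most one clique, so the assignments are joined. Conversely, suppose two satisfying assignments differ in one variable. Each clause has a literal that is true for both, since otherwise it would contain that variable and its negation. We can move the choice in each clause to such a literal and then change the variable, each time removing one vertex and adding another. Thus $I$ and $I'$ are $k$-equivalent in $G_0$ exactly when the assignments are joined.

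Now let $G$ be $G_0$ together with a vertex $v_*$ adjacent to all vertices outside $I'$, and let $J=I'\cup\{v_*\}$. Every independent set containing $v_*$ lies in $J$, which gives (1). If $I$ is $k$-equivalent to $I'$ in $G_0$, then it is $k$-equivalent to $J$ in $G$. Conversely, in a $k$-equivalence from $I$ to $J$, the last set before $v_*$ first appears is a subset of $I'$ of size at least $k$. So $I$ is $k$-equivalent to $I'$ in $G_0$.
\end{proof}

\section{Construction of the knots}\label{construction}

In this section we define $L_I$ and prove the first half of Theorem~\ref{graph}. We start with two ways for a strand $a$, oriented to the right, to pass downward behind $d$ parallel strands $c_1,\ldots,c_d$, oriented to the left. Set
\[
Z_d=l_{d+2}\,\sigma_{d+1}\sigma_d\cdots\sigma_2\,r_1
\qquad\text{and}\qquad
Y_d=X_1X_2\cdots X_d,
\]
where $X_i=l_i\sigma_{i+1}r_{i+2}$. Both tangles have the strands in the order $(a,c_1,\ldots,c_d)$ on the left and $(c_1,\ldots,c_d,a)$ on the right. In $Z_d$ the strand $a$ makes one large zigzag across all the $c_i$. In $Y_d$ it has no cusps, and each $c_i$ makes a zigzag across it. For $d=1$ the following lemma is essentially a move of Fuchs and Tabachnikov \cite{FT}.

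\begin{lemma}\label{trade}
The tangle $Z_d$ with a positive zigzag added to each $c_i$ is Legendrian isotopic, relative to its ends, to $Y_d$ with a positive zigzag added to $a$.
\end{lemma}

\begin{proof}
The word $Z_0=l_2r_1$ is a positive zigzag on $a$, which settles the case $d=0$. For $d>0$, slide the zigzag on $c_1$ until it is just before the letter $\sigma_2$ of $Z_d$. There it reads $l_2r_3$. By \eqref{R2},
\[
l_2r_3\,\sigma_2r_1\sim l_1\sigma_2\sigma_1\,r_3\,\sigma_2r_1\sim l_1\sigma_2r_3\,\sigma_1\sigma_2r_1\sim X_1r_2.
\]
The word $X_1$ involves only the top two strands, so it commutes with the prefix $l_{d+2}\sigma_{d+1}\cdots\sigma_3$. We arrive at $X_1$ followed by $l_{d+2}\sigma_{d+1}\cdots\sigma_3r_2$. The latter is $Z_{d-1}$ on the strands $a,c_2,\ldots,c_d$, and induction finishes the proof.
\end{proof}

We now close up $a$ to an unknot encircling the $c_i$ twice. For $T=Z_d$ or $Y_d$, let
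\[
A_d(T)=(l_1\sigma_2\cdots\sigma_{d+1})\;T\;(l_1\sigma_2\cdots\sigma_{d+1}r_{d+2})\;(\sigma_{d+1}\cdots\sigma_2r_1).
\]
This tangle consists of the $d$ strands $c_i$ and a closed component $a$ with no self-crossings. Counting cusps, $(\tb(a),\rot(a))$ is $(-3,0)$ when $T=Z_d$ and $(-2,-1)$ when $T=Y_d$. So $\delta(a)=1$ in the first case and $\delta(a)=0$ in the second.

\begin{remark}
In the link $l_1A_1(Z_1)r_1$, the unknot $c_1$ has $\tb=-1$ and is a $(2,-1)$-cable of the core of the complement of $a$. This is the basic Legendrian large cable of \cite[Section~4]{CEM}. That the components of a link can trade classical invariants was seen earlier in \cite{DG, Moh}; see also \cite{DET}.
\end{remark}

\noindent
{\bf The links $\Lambda_I$.} Suppose $G$ has $n$ vertices. Replace every edge by $n+1$ parallel copies. Let $E$ be the set of these copies, let $m=|E|$, and let $d(v)$ be the number of them that end at $v$. Given an independent set $I$, put $T_v=Y_{d(v)}$ for $v\in I$ and $T_v=Z_{d(v)}$ for $v\notin I$. Consider the front
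\[
l_1l_2\cdots l_m\;\Bigl(\prod_v\pi_v\,A_{d(v)}(T_v)\,\overline{\pi}_v\Bigr)\;r_m\cdots r_2r_1.
\]
Here the top $m$ strands created by $l_1\cdots l_m$ are labeled by $E$ and oriented to the left. The word $\pi_v$ has at most $m^2$ letters, all among $\sigma_1,\ldots,\sigma_{m-1}$, and brings the strands of the edges ending at $v$ to the top $d(v)$ positions. The word $\overline\pi_v$ is $\pi_v$ read backwards. Neither depends on $I$. We call a rectangle around the subword $T_v$ the \emph{box} of $v$.

This link has an unknot $a_v$ for each vertex and an unknot $c_e$ for each $e\in E$. The front of $c_e$ has no self-crossings. It has two outer cusps, and two more down cusps if $e$ has an end in $I$. If $e$ has no end in $I$, we add a positive zigzag to $c_e$ in the box of one of its ends. Since $I$ is independent, every $c_e$ now has $\tb=-2$ and $\rot=1$. Finally, for each $e$ we add a small vertical translate $c'_e$ of $c_e$ with the opposite orientation. The resulting link is $\Lambda_I$. Its components satisfy
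\begin{equation}\label{model}
\delta(c_e)=1,\qquad \delta(c'_e)=0,\qquad
\delta(a_v)=\begin{cases}0& v\in I,\\ 1& v\notin I.\end{cases}
\end{equation}

\begin{lemma}\label{inequalities}
Let $\Lambda$ be any Legendrian link smoothly isotopic to $\Lambda_\emptyset$, with its components named accordingly. If $e\in E$ has ends $v$ and $w$, then
\[
\delta(c_e)+\delta(c'_e)\geq1\qquad\text{and}\qquad\delta(c_e)+\delta(a_v)+\delta(a_w)\geq2.
\]
\end{lemma}

\begin{proof}
The sublink $c_e\cup c'_e$ bounds an annulus and has linking number $2$. So \eqref{total} and Bennequin's inequality give $2-2\delta(c_e)-2\delta(c'_e)\leq0$.

The sublink $c_e\cup a_v\cup a_w$ has the smooth type of $l_1A_1(Z_1)A_1(Z_1)r_1$, where
\[
A_1(Z_1)=l_1\sigma_2\;l_3\sigma_2r_1\;l_1\sigma_2r_3\;\sigma_2r_1.
\]
At all four crossings of this tangle both strands run to the left. So $\lk(c_e,a_v)=\lk(c_e,a_w)=2$, while $\lk(a_v,a_w)=0$. For the same reason Seifert's algorithm simply deletes the letters $\sigma_2$. This turns $A_1(Z_1)$ into $l_1l_3r_1l_1r_3r_1$, which is three circles and a through strand. The sublink thus has a diagram with seven Seifert circles and eight crossings, and hence a Seifert surface with $\chi=-1$. Bennequin's inequality now reads $5-2(\delta(c_e)+\delta(a_v)+\delta(a_w))\leq1$.
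\end{proof}

\noindent
{\bf The knots $L_I$.} List the components of $\Lambda_I$ as $\Lambda^0,\ldots,\Lambda^s$, where $s=n+2m-1$, so that $\Lambda^0$ is not one of the $a_v$ and \emph{no two of the $a_v$ are consecutive}. This is possible because $m>n$. The leftmost and rightmost cusps of each component lie outside the boxes, and one is an up cusp and the other a down cusp.

For $j=1,\ldots,s$ choose a Legendrian arc $\gamma_j$ from this down cusp of $\Lambda^{j-1}$ to this up cusp of $\Lambda^j$, leaving each cusp in the direction in which it points. To be specific, let the front of $\gamma_j$ rise steeply until it is above the front of $\Lambda_I$, run horizontally, and descend steeply, with a bounded number of cusps. In the horizontal part insert a small copy of a fixed Legendrian arc knotted as a left handed trefoil. Generically the arcs are disjoint and meet $\Lambda_I$ only at their ends. They avoid the boxes, so we can use the same arcs for all $I$.

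The knot $L_I$ is obtained by opening up the two cusps at the ends of each $\gamma_j$ and joining the loose ends by two nearby vertical translates of $\gamma_j$. These translates are the sides of a thin band. The construction respects orientations, and it produces a front of polynomial size in polynomial time.

The two sides of a band are oppositely oriented. Near a cusp of $\gamma_j$ they contribute one positive crossing, one up cusp and one down cusp, and all their other crossings cancel in pairs. So they contribute nothing to $\tb$ or $\rot$. As each band removes one up and one down cusp of $\Lambda_I$, we get
\begin{equation}\label{bands}
\slk(L_I)=\slk(\Lambda_I)+s.
\end{equation}

\begin{proof}[Proof of Item~\eqref{g1} of Theorem~\ref{graph}]
Suppose $v\notin I$ and $I\cup\{v\}$ is independent. No edge $e$ ending at $v$ has an end in $I$, so in $\Lambda_I$ each such $c_e$ carries an added zigzag. Slide these zigzags along the upper parts of the $c_e$ into the box of $v$. They pass freely through crossings, including those with the bands, and they do not meet the ends of any band. Lemma~\ref{trade}, applied in the box, now replaces $Z_{d(v)}$ and these zigzags by $Y_{d(v)}$ and one positive zigzag on $a_v$. The translates $c'_e$ follow the $c_e$ throughout. The result is $S_+(L_{I\cup\{v\}})$.

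It follows that $L_{I,k}$ is isotopic to $L_{I\cup\{v\},k}$ when $k\leq|I|$, which gives the second assertion.
\end{proof}

In particular all the $L_I$ have the same knot type, which we call $K_G$. They are related by smooth isotopies that fix a neighborhood of the bands.

\section{Underlying sets}\label{underlying}

We now show how to undo the band sums in an arbitrary Legendrian representative of $K_G$. Let $L$ be a Legendrian link. A smooth ball $B$ is a \emph{knotted ball} for $L$ if $B\cap L$ consists of the two long sides, oppositely oriented, of a band in $B$ whose core is a properly embedded arc knotted as a left handed trefoil. Cutting this band across its middle turns $L$ into a smooth link $L^B$. A \emph{cut of $L$ in $B$} is a Legendrian link $L'$ such that
\begin{enumerate}
\item $L'$ is obtained from $L^B$ by a smooth isotopy with compact support in the interior of $B$, and
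\item $\slk(L')=\slk(L)-1$.
\end{enumerate}
We stress that $B$ is not assumed to be related to the contact structure in any way. The proof of the next lemma opens a satellite along a convex meridional disk, a technique also used in \cite{EV}.

\begin{lemma}\label{cut}
A Legendrian link has a cut in every knotted ball.
\end{lemma}

\begin{proof}
Take a slightly smaller ball inside $B$ and remove from it a tubular neighborhood of the core that contains the band. What is left is a trefoil exterior. Its complement $N$ is a solid torus that contains $L$ and whose core is a left handed trefoil. A cross section of the tube is a meridional disk of $N$ that meets $L$ in two points of opposite sign and the band in an arc joining them.

By Theorem~\ref{thick} we can add a collar to $N$ to get a standard neighborhood of a Legendrian knot. The collar lies in the interior of $B$ and misses $L$. Extending the meridional disk across it gives a disk $D$ in the interior of $B$ that has Legendrian boundary with $\tb=-1$ and still meets $L$ in just two points $p$ and $q$. Make $D$ convex as in Section~\ref{convex}. The perturbation is $C^\infty$-small near $L$, so the intersection remains two transverse points.

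Let $O$ be as in Lemma~\ref{chart}. We may assume that $p$ and $q$ lie in $O$ and have different $z$-coordinates. Indeed, since $O$ is dense there are points $p'$ and $q'$ with these properties arbitrarily near $p$ and $q$. We replace $D$ by its image under a contactomorphism, $C^1$-close to the identity, that takes $p'$ to $p$ and $q'$ to $q$.

For small $\epsilon$, the link $L$ now meets $D\times[-\epsilon,\epsilon]$ in two oppositely oriented arcs. They lie in $O\times[-\epsilon,\epsilon]$, and their fronts in the $(x,z)$-plane are two disjoint graphs over $[-\epsilon,\epsilon]$. Replace the middle parts of these graphs by a right cusp joining the two left ends and a left cusp joining the two right ends, with no crossings. Because $y$ ranges over all of $\R$, the new front lifts to $O\times[-\epsilon,\epsilon]$. This defines a Legendrian link $L'$.

On each of the two new arcs $x$ has a single critical point. So $L'$ is smoothly obtained from $L$ by surgery along an arc in $D$ from $p$ to $q$, using the product framing. Such an arc is unique up to isotopy, and hence $L'$ is isotopic to $L^B$ inside $B$. The changes in $\tb$ and $\rot$ can be computed in the chart, as it is contractible. We added one up cusp, one down cusp and no crossings, so $\tb$ drops by one and $\rot$ is unchanged.
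\end{proof}

Fix small disjoint knotted balls $B_1,\ldots,B_s$ for $L_\emptyset$ around the trefoils in $\gamma_1,\ldots,\gamma_s$. Fix also a point $p_i\in L_\emptyset\cap\Lambda^i$ for each $i$, close to the end of a band. Let $L$ be any Legendrian knot of type $K_G$. Its \emph{level} is
\[
\ell(L)=\tfrac12\bigl(\slk(L)-\slk(L_\emptyset)\bigr),
\]
so that $\ell(L_{I,k})=k$. A \emph{marking} of $L$ is an orientation preserving diffeomorphism $\phi$ of $S^3$ that takes $L_\emptyset$ to $L$ as an oriented knot.

Given a marking, use Lemma~\ref{cut} to choose a cut of $L$ in each $\phi(B_j)$, and perform all these cuts at once. The result is a Legendrian link $\Lambda$ of the smooth type of $\Lambda_\emptyset$, whose $i^{\text{th}}$ component is the one through $\phi(p_i)$. Naming the components accordingly, we call
\[
U=\{v : \delta(a_v)=0\text{ in }\Lambda\}
\]
an \emph{underlying set} of $(L,\phi)$. It may depend on the cuts.

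\begin{lemma}\label{size}
If $\ell(L)\geq0$, then every underlying set of $(L,\phi)$ is independent and has at least $\ell(L)$ elements.
\end{lemma}

\begin{proof}
By additivity, $\slk(\Lambda)=\slk(L)-s$. With \eqref{bands} this gives $\slk(\Lambda)-\slk(\Lambda_\emptyset)=2\ell(L)$. The two links have the same linking numbers. So by \eqref{total} and \eqref{model}, the sum of $\delta$ over the components of $\Lambda$ is $n+m-\ell(L)$.

Let $t$ be the number of edges of $G$ with both ends in $U$. The components $a_v$ contribute at least $n-|U|$ to the sum. By Lemma~\ref{inequalities} each pair $c_e,c'_e$ contributes at least $1$, and it contributes at least $2$ for the $(n+1)t$ elements of $E$ with both ends in $U$. Therefore
\[
\ell(L)\leq|U|-(n+1)t.
\]
As $\ell(L)\geq0$ and $|U|\leq n$, we get $t=0$ and $|U|\geq\ell(L)$.
\end{proof}

The next lemma plays the role that Colin's isotopy discretization \cite{Col} plays in \cite[Section~3]{CEM}. We do not need to analyze individual bypasses, since it is enough to know which components a change of cut can affect.

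\begin{lemma}\label{invariance}
Suppose $\ell(L)=k\geq0$, and let $\phi_t$, $t\in[0,1]$, be a smooth path of markings of $L$. Then every underlying set of $(L,\phi_0)$ is $k$-equivalent to every underlying set of $(L,\phi_1)$.
\end{lemma}

\begin{proof}
First fix a marking $\phi$ and consider two choices of cuts. Since the balls are disjoint, we can pass from one choice to the other by changing the cut in one ball at a time. Only the components numbered $j-1$ and $j$ meet $\phi(B_j)$, so a change in this ball leaves all other components exactly as they were. At most one of these two components is an $a_v$. Hence each step adds or removes at most one vertex. By Lemma~\ref{size}, all the intermediate sets are independent and of size at least $k$. So the underlying sets of $(L,\phi)$ lie in a single $k$-equivalence class.

It remains to see that this class is locally constant along the path. Fix $t_0$ and a cut $L'_j$ in each $\phi_{t_0}(B_j)$. Let $C_j$ be a compact set in the interior of $B_j$ outside of which $L_\emptyset^{B_j}$ agrees with $L_\emptyset$. Choose an interval about $t_0$ so short that for each $t$ in it, the interior of $\phi_t(B_j)$ contains both
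\begin{itemize}
\item the support of the isotopy from $\phi_{t_0}(L_\emptyset^{B_j})$ to $L'_j$, and
\item the sets $\phi_\tau(C_j)$ for all $\tau$ between $t_0$ and $t$.
\end{itemize}
The links $\phi_\tau(L_\emptyset^{B_j})$ agree with $L$ outside the latter sets. By isotopy extension, $L'_j$ is therefore also a cut in $\phi_t(B_j)$. The point $\phi_t(p_i)$ moves continuously along a part of $L$ that the cuts leave alone, so the numbering of the components does not change. Thus the same set underlies $(L,\phi_t)$ for all $t$ in the interval.
\end{proof}

\begin{proof}[Proof of Item~\eqref{g2} of Theorem~\ref{graph}]
If $I$ is $k$-equivalent to $J$ with $|J|\geq k+h$, then $L_{I,k}$ is isotopic to $S_+^{|J|-k}(L_J)$ by Item~\eqref{g1}. So (a) implies (b), and clearly (b) implies (c).

Assume (c). By the facts recalled in Section~\ref{invariants}, some negative stabilization $M$ of $L_{I,k}$ is Legendrian isotopic to an $h$-fold positive stabilization. We have $\ell(M)=k$.

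We can draw $M$ by adding zigzags to the part of $L_I$ that comes from $\Lambda^0$, away from the bands. It then has a marking $\phi_0$ that is the identity on the $B_j$ and the $p_i$. Cut each band in the front, inside $B_j$, by replacing two parallel segments with a pair of cusps. The stubs of the bands contribute nothing to $\tb$ or $\rot$, and $\Lambda^0$ is not one of the $a_v$. So the numbers $\delta(a_v)$ are given by \eqref{model}, and $I$ is an underlying set of $(M,\phi_0)$.

Legendrian isotopies extend to ambient contact isotopies. So there is a ball $Q$ meeting $M$ in one unknotted arc, and a smooth isotopy supported in $Q$ that takes $M$ to a Legendrian knot $M'$ with $\slk(M')=\slk(M)+2h$. The ball $Q$ may meet the $B_j$ in a complicated way. However, a smooth isotopy of the pair $(S^3,M)$ shrinks $Q$ into a small neighborhood of any chosen point of $M$. Composing $\phi_0$ with the inverse of such an isotopy gives a path of markings $\phi_t$ of $M$ for which the balls $\phi_1(B_j)$ and the points $\phi_1(p_i)$ miss $Q$.

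Choose cuts for $\phi_1$, and let $U$ be the underlying set. By Lemma~\ref{invariance}, $U$ is $k$-equivalent to $I$. Following $\phi_1$ by the isotopy supported in $Q$ gives a marking of $M'$ with the same balls and points. By additivity, the same modifications inside these balls are cuts of $M'$. Let $U'$ be the resulting underlying set.

The links obtained from $M$ and $M'$ differ only in $Q$, on a single component, and the value of $\delta$ on that component drops by $h$. Hence $U\subset U'$. Since $\ell(M')=k+h$, Lemma~\ref{size} says that $U'$ is independent and has at least $k+h$ elements. Adding the vertices of $U'\setminus U$ one at a time shows that $U$, and therefore $I$, is $k$-equivalent to $U'$. This is (a).
\end{proof}

\section{Results on complexity}\label{complexity}

We now combine Theorem~\ref{graph} with Lemma~\ref{reduction}, starting with the hardness of the two isotopy problems.

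\begin{proof}[Proof of Theorem~\ref{main}]
Given an instance of the problem in Theorem~\ref{sat}, let $G$, $k$, $I$ and $J$ be as in Lemma~\ref{reduction}. In polynomial time we compute fronts of
\[
L_{I,k}=S_+(L_I)\qquad\text{and}\qquad L_{J,k}=S_+^2(L_J),
\]
and braid words for their positive push-offs. Both knots become $L_\emptyset$ after $k$ positive stabilizations. So they have the same knot type, Thurston-Bennequin invariant and rotation number, and their push-offs have the same self-linking number.

If the two assignments are joined, then $I$ and $J$ are $k$-equivalent. By Item~\eqref{g1} of Theorem~\ref{graph} the two knots are Legendrian isotopic, and so their push-offs are transversely isotopic.

If the assignments are not joined, then $I$ is not $k$-equivalent to any independent set of size at least $k+2$. By Item~\eqref{g2} of Theorem~\ref{graph} the push-off of $L_{I,k}$ is not a double stabilization, whereas that of $L_{J,k}$ is. So the push-offs are not transversely isotopic, and the knots are not Legendrian isotopic.
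\end{proof}

\begin{proof}[Proof of Corollary~\ref{moves}]
A move changes the length of a word by a bounded amount and can be checked in polynomial time. So a polynomial bound on the number of moves would put the corresponding isotopy problem in NP. By Theorem~\ref{main} this would give $\mathrm{NP}=\mathrm{PSPACE}$.
\end{proof}

We finish with the problem of recognizing double positive stabilizations.

\begin{proof}[Proof of Theorem~\ref{complete}]
By Lemma~\ref{reduction} and Item~\eqref{g2} of Theorem~\ref{graph}, the knot $L_{I,k}$ above is a double positive stabilization exactly when the two assignments are joined. So the problem is PSPACE-hard.

For the upper bound, convert the given front into a rectangular diagram $R$. Applying Theorem~\ref{monotone} twice, we see that $L_R$ is a double positive stabilization if and only if $R$ admits a sequence of exchange moves and positive destabilizations containing two of the latter. No diagram in such a sequence is larger than $R$. A nondeterministic machine can therefore guess the sequence one move at a time in polynomial space, and Savitch's theorem \cite{Sav} puts the problem in PSPACE.
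\end{proof}

\end{document}
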